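\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\title[Self-repelling walks in higher dimensions]{Shape Theorem and uniform limit law for the self-repelling random walk with directed edges in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the strongly self-repelling random walk with directed edges is recurrent and travels a distance of order $n^{1/(d+1)}$ on every $d$-dimensional lattice of degree three, and on $\Z^d$ with generic initial local times attached to the axes. Its local times converge to a cone, and its position at a slightly randomized time obeys a local limit theorem whose limit is uniform on a convex body.
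\end{abstract}

\maketitle

\section{Introduction}

T\'oth and Vet\H{o} \cite{tv} introduced a random walk on $\Z$ which is repelled by the directed edges it has already crossed. The definition makes sense in every dimension. Call a connected, locally finite simple graph $G=(V,E)$ \emph{periodic} if $0\in V\subset\R^d$, bounded sets contain finitely many vertices, and the translations by $\Z^d$ are automorphisms of $G$. Fix $\beta>0$ and periodic initial local times $b(x,y)$ on the directed edges. The walk starts at $X(0)=0$ and, on the event $X(n)=x$, jumps to $y\sim x$ with probability
\begin{equation}\label{def}
P\big(X(n+1)=y\,\big|\,X(0),\dots,X(n)\big)=\frac{e^{-\beta(l(n,x,y)+b(x,y))}}{\sum_{z\sim x}e^{-\beta(l(n,x,z)+b(x,z))}}\,,
\end{equation}
where
$$
l(n,x,y)=\#\{0\le j<n:\ X(j)=x,\ X(j+1)=y\}\,.
$$

For $G=\Z$ and $b=0$ this is the walk of \cite{tv} with weight function $w(z)=e^{\beta z/2}$. In that case the rescaled local times converge to a triangle \cite{tv}, and Mountford, Pimentel and Valle \cite{mpv} proved that $X(n)/\sqrt n$ is asymptotically uniform on $(-1,1)$. Finer results are in \cite{m,mm}. All these works rest on the Ray-Knight description of the local times as a Markov chain in space, which is not available for $d\ge2$. We prove that the triangle and the uniform law nevertheless have counterparts in all dimensions. Let $D$ be the sum of the degrees of the vertices in $[0,1)^d$.

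\begin{theorem}\label{main}
Suppose that one of the following holds.
\begin{itemize}
\item[(A)] $G$ is periodic with all degrees at most $3$, and $b=0$.
\item[(B)] $G=\Z^d$ and $b(x,x\pm e_i)=b_i$, where $b_1,\dots,b_d\in[0,1)$ are distinct.
\end{itemize}
For every sufficiently large $\beta$ there is a convex, positively homogeneous function $\mu$ on $\R^d$, positive away from $0$, with the following properties. Put
$$
K=\{\mu\le1\}\,,\qquad h_n=\Big(\frac{(d+1)\,n}{D\,|K|}\Big)^{1/(d+1)},
$$
where $|K|$ is the volume of $K$.
\begin{itemize}
\item[(i)] Almost surely,
$$
\lim_{n\to\infty}\ \sup_{x\sim y}\Big|\frac{l(n,x,y)}{h_n}-\Big(1-\frac{\mu(x)}{h_n}\Big)_+\Big|=0\,.
$$
In particular the walk is recurrent. More precisely, there are a deterministic function $g(x)=\mu(x)+o(|x|)$ and random integers $k_n\sim h_n$ such that, almost surely, for every $\delta>0$,
$$
\sup_{x\sim y}\big|l(n,x,y)-(k_n-g(x))_+\big|=O(h_n^{1/2+\delta})\,.
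$$
\item[(ii)] Almost surely, for every $\eta\in(0,1)$ and all large $n$,
$$
V\cap(1-\eta)h_nK\subset\{X(0),\dots,X(n)\}\subset(1+\eta)h_nK\,.
$$
\item[(iii)] Let $w_n$ be integers with $n^{d/(d+1)}\log^2n\ll w_n\ll n$, and let $U_n$ be uniform on $\{1,\dots,w_n\}$ and independent of the walk. For every $\eta\in(0,1)$, uniformly in $y\in V\cap(1-\eta)h_nK$,
$$
P\big(X(n+U_n)=y\big)=(1+o(1))\,\frac{\deg(y)}{D\,|K|\,h_n^d}\,.
$$
Hence $X(n+U_n)/h_n$ converges in law to the uniform distribution on $K$.
\end{itemize}
\end{theorem}

Case (A) contains the hexagonal lattice, and graphs of every dimension, such as $\Z^d$ with each vertex replaced by a cycle of length $2d$. In case (B) the $b_i$ may be as small as we like. So for $d\ge3$ self-repulsion makes the walk recurrent on graphs where simple random walk is transient.

Theorem \ref{main} comes from a necessary and sufficient criterion. A \emph{rule} $p$ assigns to each vertex $x$ and each vector $l\in\Z^{\{y:\,y\sim x\}}$ a probability $p_x(l,\cdot)$ on the neighbors of $x$. We require it to be periodic, and unchanged when a constant is added to $l$. The $p$-walk leaves $x$ at time $n$ according to $p_x(l(n,x,\cdot),\cdot)$. A rule $p^0$ is \emph{greedy} if it only charges least used edges, and a rule $p$ is an \emph{$\epsilon$-perturbation} of $p^0$ if $p\ge(1-\epsilon)p^0$. Let $\rho_x$ be the largest distance from $x$ reached by the $p^0$-walk started at $x$ before its $\deg(x)$-th return to $x$.

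\begin{theorem}\label{crit}
For a greedy rule $p^0$ on a periodic graph, the following are equivalent.
\begin{itemize}
\item[(a)] $\liminf_{L\to\infty}L^d\max_xP(\rho_x>L)=0$.
\item[(b)] For some $M<\infty$, the $p^0$-walk satisfies
$$
\limsup_{n\to\infty}P\Big(\max_{j\le n}|X(j)|\le Mn^{1/(d+1)}\Big)>0\,.
$$
\item[(c)] There is $\epsilon_0>0$ such that, for every $\epsilon_0$-perturbation $p$ of $p^0$, the $p$-walk satisfies (i)--(iii) for some $\mu$.
\end{itemize}
\end{theorem}

In Appendix \ref{ap:ex} we verify the criterion for the greedy limits of (A) and (B), and for a rotation invariant rule on $\Z^2$.

\medskip

{\it Remark:} We do not treat small $\beta$, nor $\Z^d$, $d\ge2$, with equal $b_i$. In the latter case Theorem \ref{crit} only reduces the problem, for large $\beta$, to condition (a) for uniform tie-breaking. Unlike \cite{mpv}, we do not obtain the uniform law at deterministic times. In the generality of Theorem \ref{crit}, the lower bound on $w_n$ is optimal up to the logarithmic factor; see the end of Appendix \ref{ap:ex}.

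\medskip

{\it Remark:} The closest earlier work is that of Bou-Rabee and Peres \cite{bp}. They prove recurrence and a shape theorem at scale $n^{1/3}$ for the rotor walk with independent uniform initial rotors, on $\Z^2$ and on doubly periodic graphs of maximum degree three. From them we take the idea of treating the number of returns to the origin as a passage time, the reduction to a block event, and the argument for degree three, which uses the live paths of Angel and Holroyd \cite{ah}. The rotor walk is deterministic given the initial rotors, and it crosses each directed edge at most once per circuit \cite{flp}. Its range is therefore obtained by iterating one monotone map. This structure is absent from (\ref{def}), where non-greedy steps occur at all times and the discrepancy between the edges at a vertex is unbounded. We replace it by barriers built from Lipschitz percolation \cite{lip}, and by a martingale estimate in the spirit of Kesten \cite{k}. Shape theorems for walks with a drift towards the origin were recently obtained in \cite{bnps}. For strongly once-reinforced random walk the same exponent is conjectured, and the lower bound on the range is proved in \cite{bp2}.

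\section{Notation and preliminary results}\label{sec:not}

We write $|\cdot|$ for the sup norm, $\dist$ for the corresponding distance, and $\Delta\ge2$ for the maximal degree. The set $\partial S$ consists of the vertices outside $S$ with a neighbor in $S$. By periodicity, edges have bounded length and the graph distance from $x$ to $y$ is at most $C|x-y|$.

Fix a greedy rule $p^0$ and an $\epsilon$-perturbation $p=(1-\epsilon)p^0+\epsilon p^1$. We use the stack representation of Diaconis and Fulton \cite{df}, arranged so as to be stationary in the direction of the stacks. A \emph{cell} is a pair $(x,k)\in V\times\Z$, and $k$ is its \emph{level}. Cells carry independent variables $\omega(x,k)$. Each of these consists of $\deg(x)$ independent pairs, made of a uniform variable and an independent Bernoulli($\epsilon$) variable.

Fix an integer $f$, the \emph{floor}. The \emph{stack at $x$ above $f$} has one \emph{instruction}, a neighbor of $x$, at each height $t>f$ in $\deg(x)^{-1}\Z$. Put
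$$
N^f_{x,y}(t)=f+\#\{\text{instructions at $x$ of height in $(f,t]$ equal to $y$}\}\,.
$$
The instructions are generated from the bottom up. The one at height $k-1+i/\deg(x)$, $1\le i\le\deg(x)$, uses the $i$-th pair of $\omega(x,k)$. It is sampled by means of the uniform variable, from $p^0$ if the Bernoulli variable is $0$ and from $p^1$ otherwise, the rule being evaluated at the current vector $N^f_{x,\cdot}$. The \emph{walk above $f$} follows at each step the lowest unused instruction at its position. It has the law of the $p$-walk, and we take $X$ to be the walk from $0$ above the floor $0$.

A \emph{profile} is a function $u\ge f$ on $V$ with $u(x)\in\deg(x)^{-1}\Z$. We identify it with the set of instructions that lie at or below it. It is \emph{stable} if
\begin{equation}\label{stable}
\sum_{y\sim x}N^f_{y,x}(u(y))\le\deg(x)\,u(x)\qquad\text{for all }x\,,
\end{equation}
that is, if no vertex is pointed to by more instructions of $u$ than it carries. It is \emph{balanced} if it is stable and its \emph{support} $\{u>f\}$ is finite. Summing over $x$ shows that a balanced profile satisfies (\ref{stable}) with equality. The next lemma collects forms of the well-known least action principle.

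\begin{lemma}\label{least}
\begin{itemize}
\item[(1)] Let $A$ consist of an initial segment of each of a family of stacks, and suppose that no vertex is pointed to by more instructions of $A$ than it carries. Then the walk from $x$ uses only instructions of $A$ until it is at $x$ with no instruction of $A$ left there.
\item[(2)] The minimum of two stable profiles is stable. The maximum of two balanced profiles is balanced.
\item[(3)] Let $k>f$ be an integer. If some balanced profile has $u(x)\ge k$, then there is a least one, $H^f_{x,k}$. It consists of the instructions used by the walk from $x$ up to its $(k-f)\deg(x)$-th return, and $H^f_{x,k}(x)=k$. For $k\le f$ put $H^f_{x,k}\equiv f$.
\item[(4)] Suppose that all these profiles exist. Then
\begin{equation}\label{trans}
H^f_{x,k}(y)\ge j\quad\Longrightarrow\quad H^f_{x,k}\ge H^f_{y,j}\,.
\end{equation}
If $S$ is finite, $x\in S$ and $H^f_{x,k}\le j$ on $\partial S$, then
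\begin{equation}\label{maxp}
H^f_{x,k}(z)\le\max_{y\in\partial S}H^f_{y,j}(z)\qquad\text{for all }z\notin S\,.
\end{equation}
\end{itemize}
\end{lemma}

\noindent\textbf{Proof:} Suppose that the walk, having used only instructions of $A$, is at $y\ne x$ with none left there. Then it has entered $y$ once more than the number of instructions of $A$ at $y$, which is impossible. This gives (1), and (3) follows because the instructions of a closed walk form a balanced profile.

The first part of (2) holds because the $N^f_{y,x}$ are non-decreasing. For the second, let $u,u'$ be balanced. Then $u$, $u'$ and $u\wedge u'$ satisfy (\ref{stable}) with equality. Both sides of (\ref{stable}) have the same sum over the pair $u\vee u',u\wedge u'$ as over the pair $u,u'$. So $u\vee u'$ satisfies it with equality too.

Minimality gives (\ref{trans}). For (\ref{maxp}), write $H=H^f_{x,k}$ and let $u$ be the balanced profile on the right side. Define $v=H$ on $S$ and $v=H\wedge u$ elsewhere. On $S\cup\partial S$ we have $v=H$, and $v\le H$ everywhere, so (\ref{stable}) holds for $v$ at these vertices. At the other vertices it holds by (2). Since $v(x)\ge k$, we get $H\le v$. $\square$

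\medskip

A cell $(x,k)$ is \emph{regular} if $N^f_{x,y}(k)=k$ for all $y\sim x$ and all $f\le k$. In that case the stacks at $x$ above any two floors $f,f'\le k$ coincide above height $k$.

The \emph{ideal stacks} are obtained by setting all Bernoulli variables to $0$. In them, the instructions at $x$ with heights in $(k-1,k]$ list each neighbor once, in an order that depends only on $\omega(x,k)$. So constant integer profiles are stable for the ideal stacks. Run the walk from $x$ on the ideal stacks above the floor $k-1$, until its $\deg(x)$-th return. By Lemma \ref{least}(1) it uses only instructions of level $k$. Let $\rho_{x,k}$ be the largest distance from $x$ that it reaches, which has the law of $\rho_x$. If $\rho_{x,k}<\infty$, let $\bar H_{x,k}$ be the profile that it uses.

Our working hypothesis is that, along the integers,
\begin{equation}\label{block}
\liminf_{L\to\infty}P\Big(\max_{x\in V\cap[0,L)^d}\rho_{x,1}>L\Big)=0\,.
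\end{equation}
It follows from (a) by a union bound. In Sections \ref{sec:not} to \ref{sec:conc} we prove that it implies (c). The other implications of Theorem \ref{crit} are in Appendix \ref{ap:crit}.

\begin{lemma}\label{surf}
Assume (\ref{block}). There are $\epsilon_0,C>0$ and $c_0\in(0,1)$, depending only on $G$ and $p^0$, such that for $\epsilon\le\epsilon_0$ there is a random family of functions $F:V\to\Z$, called \emph{surfaces}, with the following properties.
\begin{itemize}
\item[(1)] The maximum of finitely many surfaces is a surface.
\item[(2)] If $F$ is a surface, all cells $(y,F(y))$ are regular. Moreover there is a function $W_F$ with $F\le W_F\le F+1$ such that $W_F\vee f$ is a balanced profile above $f$, for every floor $f$.
\item[(3)] Almost surely, for every cell $(x,k)$ there is a surface $F_{x,k}$ with $F_{x,k}(x)\ge k$. For all $s\ge0$,
$$
P\big(F_{x,k}(y)+1\le k+s-c_0|y-x|\ \text{ for all }y\big)\ge1-Ce^{-s}.
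$$
\end{itemize}
\end{lemma}

The proof is given in Appendix \ref{ap:surf}. From now on we assume (\ref{block}) and $\epsilon\le\epsilon_0$. By (2) and (3), all the profiles $H^f_{x,k}$ exist almost surely.

For an integer $R$ put $r=\lceil\log^2R\rceil$, and let $c=c_0/2$. Let $\Omega_R$ be the event that
\begin{equation}\label{omega}
F_{x,k}(y)+1\le k+r-c|y-x|\quad\text{whenever }|k|\le R^3\text{ and }|x|\wedge|y|\le R^3 .
\end{equation}
Using (3) with $s=r+c(|x|-R^3)_+$ and summing over the cells, we get $P(\Omega_R^c)\le CR^{3(d+1)}e^{-r}$. So $\Omega_R$ has \emph{overwhelming probability}, meaning that its complement has probability $O(R^{-A})$ for every $A$. Note that on $\Omega_R$, for $|x|,|k|\le R^3$, the stack at $x$ has a regular level in $[k,k+r]$, namely $F_{x,k}(x)$.

\begin{lemma}\label{cone}
There is $C_1$ such that for large $R$, on $\Omega_R$, for $|x|,|k|\le R^2$ and all floors $f$,
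\begin{align}
H^f_{x,k}(y)&\le f\vee\big(k+r-c|y-x|\big)&&\text{for all }y\,,\label{up}\\
H^f_{x,k}(y)&\ge k-C_1r|y-x|&&\text{for }|y|\le R^2,\label{low}\\
H^f_{x,k}\vee(f'+r)&=H^{f'}_{x,k}\vee(f'+r)&&\text{for }f'\ge f,\ |f'|\le R^2.\label{floor}
\end{align}
\end{lemma}

\noindent\textbf{Proof:} The bound (\ref{up}) follows from Lemma \ref{surf}(2), minimality and (\ref{omega}). It holds in fact for $|x|,|k|\le R^3$.

For (\ref{low}), let first $y\sim x$, $|x|,|k|\le R^3/2$ and $k>f$, and write $H=H^f_{x,k}$. Every neighbor $y'$ of $x$ has $H(y')\le k+r$ and has a regular level in $[k+r,k+2r]$. Hence $N^f_{y',x}(H(y'))\le k+2r$. These $\deg(x)$ numbers add up to $\deg(x)k$, so
$$
N^f_{y,x}(H(y))\ge k-2(\Delta-1)r\,.
$$
Let $j\in[k-(2\Delta+1)r,\,k-2\Delta r]$ be a regular level at $y$. Either $j<f$, or $N^f_{y,x}(j)=j<k-2(\Delta-1)r$. In both cases $H(y)>j$. Thus $H(y)\ge k-(2\Delta+1)r$, and this is trivially true if $k\le f$. Iterating along a shortest path by means of (\ref{trans}) gives (\ref{low}).

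For (\ref{floor}), let $\Lambda$ be a finite set containing $x$ and the supports of $H=H^f_{x,k}$ and $H'=H^{f'}_{x,k}$. Put
\begin{equation}\label{sheet}
F=\max_{y\in\Lambda}F_{y,f'}\,,\qquad W=W_F\,.
\end{equation}
On $\Lambda$ we have $F\ge f'$, so the stacks above $f$ and above $f'$ coincide there above $W$. The profiles $H\vee W$ and $W\vee f$ are balanced above $f$. The instructions between them lie in $\Lambda$, and each vertex is pointed to by as many of them as it carries. Adding them to $W\vee f'$ therefore gives a balanced profile above $f'$. Its value at $x$ is at least $k$, so $H'\le H\vee W\vee f'$. Exchanging the two floors gives $H\le H'\vee W$. Finally, $W(y)\le f'+r$ for $|y|\le R^3$ by (\ref{omega}), while $H(y),H'(y)\le f'$ for $|y|>R^3$ by (\ref{up}). $\square$

\medskip

Almost surely $\Omega_R$ holds for all large $R$. Then (\ref{low}), and (\ref{floor}) with $f'=-R^2$, show that $H^f_{x,k}(y)$ is eventually constant as $f\to-\infty$. We denote the limit by $H_{x,k}(y)$. It satisfies (\ref{trans}), (\ref{maxp}) and Lemma \ref{cone} with $f=-\infty$, and it has two further properties.
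\begin{itemize}
\item[(S)] For $v\in\Z^d$ and $j\in\Z$, the family $\big(H_{x+v,k+j}(y+v)-j\big)_{x,k,y}$ has the same law as $\big(H_{x,k}(y)\big)_{x,k,y}$.
\item[(L)] On $\Omega_R$, for $|x|,|k|\le R^2$, the function $H_{x,k}$ does not change if $\omega$ is modified at levels larger than $k+r$.
\end{itemize}
Indeed, the law of $\omega$ is invariant under shifts. By (\ref{up}), the walks that define the $H^f_{x,k}$, $f<k$, use no instruction above $k+r$.

\section{The shape theorem and the local limit theorem}\label{sec:llt}

Let $g(x,z)$ be the smallest median of $-H_{x,0}(z)$. It is the typical number of levels lost on the way from $x$ to $z$, and it is periodic by (S). The main estimate is that this loss is concentrated.

\begin{lemma}\label{conc}
For every $\delta>0$, with overwhelming probability,
$$
\big|H_{x,k}(z)-k+g(x,z)\big|\le R^{1/2+\delta}\qquad\text{for all }|x|,|z|\le R,\ |k|\le R^2 .
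$$
\end{lemma}

Section \ref{sec:conc} contains the proof. Here we deduce (i)--(iii), starting with the construction of $\mu$.

\begin{lemma}\label{norm}
There is a convex, positively homogeneous function $\mu$ with $c_0|y|\le\mu(y)\le C|y|$ and $g(0,y)=\mu(y)+o(|y|)$ as $|y|\to\infty$ in $V$.
\end{lemma}

\noindent\textbf{Proof:} Lemma \ref{surf}, with a large fixed $s$, gives
\begin{equation}\label{glow}
g(x,z)\ge c_0|x-z|-C\,.
\end{equation}
Let $|x|,|y|,|z|\le R$ and $k=\lfloor H_{x,0}(y)\rfloor$. On $\Omega_R$ we have $|k|\le R^2$, and $H_{x,0}(z)\ge H_{y,k}(z)$ by (\ref{trans}). Apply Lemma \ref{conc} with $\delta=1/4$ to the three pairs. Since the event in question has positive probability for large $R$, and $g$ is periodic, we get for all $x,y,z$
\begin{equation}\label{tri}
g(x,z)\le g(x,y)+g(y,z)+C\big(1+\operatorname{diam}\{x,y,z\}\big)^{3/4}.
\end{equation}
Let $m_j=\max\{g(0,v):v\in\Z^d,\ |v|\le2^j\}$. Then $m_j\le2m_{j-1}+C2^{3j/4}$, so $m_j\le C2^j$. One more use of (\ref{tri}) gives $g(x,z)\le C(1+|x-z|)$ for all $x,z\in V$.

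By a theorem of de Bruijn and Erd\H{o}s \cite{be}, $a_n/n$ converges in $[-\infty,\infty)$ whenever $a_{m+n}\le a_m+a_n+\phi(m+n)$, with $\phi$ non-decreasing and $\sum\phi(n)/n^2<\infty$. So $\mu(v)=\lim_ng(0,nv)/n$ exists for $v\in\Z^d$. It is subadditive, homogeneous under multiplication by positive integers, and lies between $c_0|v|$ and $C|v|$. It therefore extends to a convex, positively homogeneous, Lipschitz function on $\R^d$.

Fix an integer $m$. For $|y|$ large, put $n=\lfloor|y|/m\rfloor$ and choose $v\in\Z^d$ with $|v|\le m+2$ and $|y-nv|\le n$. By (\ref{tri}), $|g(0,y)-g(0,nv)|\le Cn+C|y|^{3/4}$. There are finitely many possible $v$, so $\limsup|g(0,y)-\mu(y)|/|y|\le C/m$. Let $m\to\infty$. $\square$

\medskip

We will use that, uniformly in $0\le a\le Ch$, as $h\to\infty$,
\begin{equation}\label{vol}
\sum_{z\in V}\deg(z)\,(a-\mu(z))_+=\frac{D|K|}{d+1}\,a^{d+1}+o(h^{d+1})\,.
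\end{equation}

\noindent\textbf{Proof of (i) and (ii):} Put $g(y)=g(0,y)$ and $R=\lceil10k/c\rceil$. By the Borel-Cantelli lemma, almost surely $\Omega_R$ and the conclusion of Lemma \ref{conc} hold for all large $k$. By (\ref{floor}), $|H^0_{0,k}-(H_{0,k})_+|\le r$. For $|y|>R$, both $H^0_{0,k}(y)$ and $(k-g(y))_+$ vanish, by (\ref{up}) and (\ref{glow}). Therefore
\begin{equation}\label{prof}
\sup_y\big|H^0_{0,k}(y)-(k-g(y))_+\big|=O(k^{1/2+\delta})\,.
\end{equation}
The time of the $k\deg(0)$-th return of $X$ to $0$ is $\tau_k=\sum_y\deg(y)H^0_{0,k}(y)$. By Lemma \ref{norm} and (\ref{vol}), $\tau_k\sim D|K|k^{d+1}/(d+1)$. So $k_n=\max\{k:\tau_k\le n\}$ satisfies $k_n\sim h_n$.

At time $n$, the stack at $x$ has been used up to a height $t$ between $H^0_{0,k_n}(x)$ and $H^0_{0,k_n+1}(x)$, and $l(n,x,y)=N^0_{x,y}(t)$. Comparing with the nearest regular levels below and above $t$, we get $|N^0_{x,y}(t)-t|\le r+1$. Together with (\ref{prof}) this proves (i), and the first inclusion in (ii).

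The range at time $\tau_k$ is the support of $H^0_{0,k}$. Let $S=\{H^0_{0,k}\ge2r\}$. By (\ref{floor}) and Lemma \ref{conc}, $\mu\le k+o(k)$ on $S$. For $z\notin S$ with $\dist(z,\partial S)\ge3r/c$, (\ref{maxp}) and (\ref{up}) give
$$
H^0_{0,k}(z)\le\max_{y\in\partial S}H^0_{y,2r}(z)=0\,.
$$
This proves the second inclusion. $\square$

\medskip

For (iii), as in \cite{tv,mpv}, we sum over the inverse local times at $y$. Stationarity turns this sum into a renewal count, in which one instruction is kept fixed and the floor is lowered.

\medskip

\noindent\textbf{Proof of (iii):} Write $h=h_n$, $w=w_n$, $I=(n,n+w]$ and $R=\lceil10h/c\rceil$. Fix $y\in V\cap(1-\eta)hK$. All error terms below are uniform in $y$.

Let $t$ be one of the $\deg(y)$ heights at $y$ in $(0,1]$. For $m\ge0$, let $\sigma_m(t)$ be the number of steps made by the walk from $0$ above the floor $-m$ before it uses the instruction of height $t$ at $y$. Shifting the levels by $m$, we see that $\sigma_m(t)$ has the law of the time at which $X$ uses the instruction of height $t+m$ at $y$. Hence
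$$
\sum_{j\in I}P(X(j)=y)=\sum_{t\in(0,1]}E\big[\#\{m\ge0:\sigma_m(t)\in I\}\big]\,.
$$
Since $\sigma_m(t)\ge m$, each count is at most $n+w+1$. It is thus enough to show that, on $\Omega_R$ and the event of Lemma \ref{conc} with $\delta=1/4$,
\begin{equation}\label{count}
\#\{m\ge0:\sigma_m(t)\in I\}=(1+o(1))\,\frac{w}{D|K|h^d}\,.
\end{equation}
Fix $t$, and let $\Gamma_m$ be the profile used before time $\sigma_m=\sigma_m(t)$. Then
$$
\sigma_m=\sum_z\deg(z)\,(\Gamma_m(z)+m)\,.
$$

\smallskip

\emph{Step 1: first order behavior.} Let $k_\pm=\lfloor g(y)\rfloor\pm\lceil3R^{3/4}\rceil$ and $m_1=\lceil2h\rceil$. By Lemma \ref{conc}, $H_{0,k_+}(y)>r+1$ and $H_{0,k_-}(y)<-r$. By (\ref{floor}), it follows that $H^{-m}_{0,k_+}(y)\ge t$ for all $m\ge0$, and that $H^{-m}_{0,k_-}(y)<t$ for all $m\ge2r$. Consequently
\begin{equation}\label{sand}
\Gamma_m\le H^{-m}_{0,k_+}\quad(m\ge0)\,,\qquad\Gamma_m\ge H^{-m}_{0,k_-}\quad(m\ge2r)\,.
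\end{equation}
For $0\le m\le m_1$, the supports of $H^{-m}_{0,k_\pm}$ lie in $\{|z|\le R\}$ by (\ref{up}). On this set, by (\ref{floor}) and Lemmas \ref{conc} and \ref{norm},
\begin{equation}\label{first}
H^{-m}_{0,k_\pm}(z)+m=\big(m+\mu(y)-\mu(z)\big)_++o(h)\,.
\end{equation}
So (\ref{vol}) and the definition of $h$ give
\begin{equation}\label{sig}
\sigma_m=n\Big(\frac{m+\mu(y)}{h}\Big)^{d+1}+o(n)\qquad\text{for }2r\le m\le m_1\,.
\end{equation}
For $m<2r$, the upper bound in (\ref{sand}) gives $\sigma_m\le((1-\eta)^{d+1}+o(1))n$. For $m>m_1$, (\ref{floor}) gives $H^{-m}_{0,k_-}+m\ge H^{-m_1}_{0,k_-}+m_1-r$, so that $\sigma_m\ge(2^{d+1}-o(1))n$. These values of $m$ do not contribute to (\ref{count}).

\smallskip

\emph{Step 2: the floor does not affect the order of the higher instructions.} We claim that
\begin{equation}\label{order}
\Gamma_m\vee(-m+r)=\Gamma_{m_1}\vee(-m+r)\qquad\text{for }2r\le m\le m_1\,.
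\end{equation}
Take $W$ as in (\ref{sheet}), with $f=-m_1$, $f'=-m$, $x=0$ and $k=k_+$. For either floor, call an instruction \emph{high} if it lies above $W$, and \emph{low} otherwise. The low instructions form a balanced profile.

Suppose that the walk is at $z$, either at time $0$ or just after a high instruction, and that the low instructions used so far form a union of closed walks. Then each vertex is pointed to by as many unused low instructions as it carries. By Lemma \ref{least}(1), the walk now performs a closed walk, possibly empty, of low instructions, and then uses the next high instruction at $z$. By induction, the high instructions are used in the same order as by the walk from $0$ for which the low ones have been deleted.

By (\ref{sand}), both walks stay in $\Lambda$ until they use the instruction of height $t$ at $y$. This instruction is high, since $W(y)\le-m+r<t$. On $\Lambda$ the high instructions are the same for the two floors. Hence $\Gamma_m\vee W=\Gamma_{m_1}\vee W$ on $\Lambda$. As $W\le-m+r$ on $\{|z|\le R\}$, which contains both supports, (\ref{order}) follows.

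\smallskip

\emph{Step 3: counting.} Put $\Phi(m)=\sum_z\deg(z)(\Gamma_{m_1}(z)+m)_+$, a non-decreasing function of $m\le m_1$. By (\ref{order}),
\begin{equation}\label{phi}
\sigma_m=\Phi(m)+O(rh^d)\qquad\text{for }2r\le m\le m_1\,.
\end{equation}
By (\ref{sand}) and (\ref{first}) with $m=m_1$, uniformly in $0\le m\le3h/2$,
$$
\Phi(m+1)-\Phi(m)=D|K|\,(m+\mu(y))^d+o(h^d)\,.
$$
By (\ref{sig}), $\Phi$ increases from at most $(1-\eta/2)n$ to at least $2n$ on $[2r,m_1]$. Moreover $\Phi(m)=n+o(n)$ forces $m+\mu(y)=h+o(h)$. So $\Phi$ crosses the interval $I$, enlarged by $O(rh^d)$, in steps of size $(1+o(1))D|K|h^d$. Since $rh^d=o(w)$, (\ref{phi}) gives (\ref{count}).

The probabilities just computed add up to $(1-\eta)^d+o(1)$, and $\eta$ is arbitrary. So the convergence in law follows. $\square$

\section{Proof of Lemma \ref{conc}}\label{sec:conc}

By (S) and a union bound, it suffices to consider $k=0$ and one pair $x,z$ with $|x|,|z|\le R$. Put
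$$
\xi=H_{x,0}(z)\,,\qquad J=\lceil2C_1rR\rceil\,,\qquad\psi(t)=(-J)\vee(t\wedge J)\,,\qquad Y=\psi(\xi)\,.
$$
By (\ref{up}) and (\ref{low}), $Y=\xi$ on $\Omega_R$. We reveal the levels from the top down. Let
$$
\mathcal G_j=\sigma\big(\omega(y,i):y\in V,\ i>j\big)\,,\qquad M_j=E[Y\,|\,\mathcal G_j]\,.
$$
We have no good bound for the effect of one level on $\xi$ itself. Its effect on the conditional mean, however, can be compared with a vertical shift, and vertical shifts are controlled by (S).

Fix $q\ge2$ and let $R$ be large, so that $JP(\Omega_R^c)^{1/q}\le1$. Put $j_0=-J-2r$ and $j_1=-2r$. We will show that
\begin{equation}\label{incr}
\|Y-M_{j_0}\|_q\,,\quad\|M_{j-1}-M_j\|_q\ \ (j_0<j\le j_1)\,,\quad\|M_{j_1}-EY\|_q\ \le\ Cr^2 .
\end{equation}

On $\Omega_R$ we have $\xi>j_0+r$, so (\ref{floor}) gives $\xi=H^{j_0}_{x,0}(z)$. The right side is $\mathcal G_{j_0}$-measurable. Hence $\|Y-M_{j_0}\|_q\le4JP(\Omega_R^c)^{1/q}$, which is the first bound.

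\medskip

Now let $j_0<j\le j_1$. For a large constant $C_2$, define the finite $\mathcal G_j$-measurable sets
$$
S=\{y:H^j_{x,0}(y)\ge j+2r\}\,,\qquad T=\{y\in V:\dist(y,S)\le C_2r\}\,.
$$
Note that $x\in S$. On $\Omega_R$, (\ref{floor}) gives $S=\{H_{x,0}\ge j+2r\}$, and (\ref{up}) gives $T\subset\{|y|\le R^2\}$. If $z\in S$, then $\xi=H^j_{x,0}(z)$ on $\Omega_R$. We claim that, for a suitable integer $C_3\ge2$, on $\Omega_R\cap\{z\notin S\}$,
\begin{equation}\label{sandw}
\max_{y\in T}H_{y,\,j-C_3r^2}(z)\ \le\ \xi\ \le\ \max_{y\in T}H_{y,\,j-2r}(z)+5r\,.
\end{equation}

Every $y\in T$ is within $C_2r$ of a point of $S$. So $H_{x,0}(y)\ge j-C_3r^2$, by (\ref{trans}) and (\ref{low}). One more use of (\ref{trans}) gives the lower bound.

For the upper bound let $S'=\{H_{x,0}\ge j-2r\}$. For $y\notin S$, (\ref{maxp}) and (\ref{up}) give
$$
H_{x,0}(y)\le\max_{y'\in\partial S}H_{y',\,j+2r}(y)\le j+3r-c\,\dist(y,\partial S)\,.
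$$
So $S'\cup\partial S'\subset T$ if $C_2$ is large enough. If $z\notin S'$, the upper bound is (\ref{maxp}) for the set $S'$. If $z\in S'\setminus S$, it holds because $\xi<j+2r$, $z\in T$ and $H_{z,j-2r}(z)=j-2r$. This proves (\ref{sandw}).

Let $\tilde\omega$ be obtained from $\omega$ by replacing all variables at levels $j$ and higher by independent copies. Then $\tilde\omega$ has the law of $\omega$ and is independent of $\mathcal G_{j-1}$. By (L), on $\Omega_R$ the two maxima in (\ref{sandw}) can be computed from $\tilde\omega$. For a deterministic finite set $A$ and $i\in\Z$, put
$$
\varphi(A,i)=E\Big[\psi\Big(\max_{y\in A}H_{y,i}(z)\Big)\Big]=E\Big[\psi\Big(i+\max_{y\in A}H_{y,0}(z)\Big)\Big]\,.
$$
The second equality is (S), and it shows that $\varphi(A,\cdot)$ is $1$-Lipschitz. Define the $\mathcal G_j$-measurable variable
$$
Z=\psi\big(H^j_{x,0}(z)\big)\mathbf 1_{\{z\in S\}}+\varphi(T,j-2r)\,\mathbf 1_{\{z\notin S\}}\,.
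$$
Apply $\psi$ to (\ref{sandw}) and take conditional expectations. For both $\mathcal G=\mathcal G_j$ and $\mathcal G=\mathcal G_{j-1}$ we obtain
$$
\big|E[Y\,|\,\mathcal G]-Z\big|\le Cr^2+2J\,P(\Omega_R^c\,|\,\mathcal G)\,.
$$
This gives the second bound in (\ref{incr}).

\medskip

For the third bound, take $j=j_1$ and the deterministic set $T=\{y\in V:|y-x|\le C_2r\}$. On $\Omega_R$, (\ref{up}) shows that $\xi\le r$ and that $S'=\{H_{x,0}\ge-4r\}$ satisfies $S'\cup\partial S'\subset T$. So the argument above gives (\ref{sandw}) on all of $\Omega_R$, for every position of $z$. We conclude in the same way, conditioning on $\mathcal G_{j_1}$ and on the trivial $\sigma$-field.

\medskip

Burkholder's inequality \cite{bu}, combined with Minkowski's, states that martingale differences satisfy $\|\sum d_i\|_q\le C_q(\sum\|d_i\|_q^2)^{1/2}$ for $q\ge2$. So (\ref{incr}) yields
$$
\|Y-EY\|_q\le C_q\,r^2\sqrt J\le C_q'\,R^{1/2}\log^5R\,.
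$$
Since $q$ is arbitrary, Markov's inequality shows that $|\xi-EY|\le R^{1/2+\delta}/2$ with overwhelming probability. Then every median of $\xi$ is within $R^{1/2+\delta}/2$ of $EY$, and the lemma follows. $\square$

\appendix

\section{Proof of Lemma \ref{surf}}\label{ap:surf}

Call a cell \emph{noisy} if one of its Bernoulli variables equals $1$. This has probability at most $\Delta\epsilon$. Call $(x,k)$ \emph{quiet} if, for every $j\ge1$, at most $j/\Delta$ of the cells $(x,k-j+1),\dots,(x,k)$ are noisy. A quiet cell is not noisy.

\medskip

\noindent\textbf{Claim 1:} Quiet cells are regular.

\smallskip

Fix $f\le k$ and put $e_i=\max_yN^f_{x,y}(i)-i\ge0$. Then $e_f=0$, and $e_i=0$ means that all the counts equal $i$. If $(x,i)$ is noisy, then $e_i\le e_{i-1}+\Delta-1$.

Suppose that $(x,i)$ is not noisy, so that its instructions are greedy. If $e_{i-1}=0$, they list each neighbor once and $e_i=0$. If $e_{i-1}\ge1$, the total deficit of the counts with respect to their maximum is at least $\deg(x)$. Then the maximum does not move, and $e_i=e_{i-1}-1$.

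Assume that $e_k>0$, and let $k-j$ be the last level before $k$ at which $e$ vanishes. If $\nu$ of the levels in $(k-j,k]$ are noisy, then $0<e_k\le(\Delta-1)\nu-(j-\nu)$. So $\nu>j/\Delta$, and $(x,k)$ is not quiet.

\medskip

\noindent\textbf{Claim 2:} If $\theta=8(\Delta\epsilon)^{1/\Delta}\le1$, the probability that $m$ given cells all fail to be quiet is at most $\theta^m$.

\smallskip

By independence we may assume that the cells lie over one vertex. Suppose that none is quiet. Choose an interval of levels, ending at the highest given cell, in which the fraction of noisy cells exceeds $1/\Delta$. Repeat with the highest given cell not yet covered, and so on. This produces disjoint intervals of total length $n\ge m$, which are determined by the sequence of their lengths. There are at most $2^n$ such sequences, and each has probability at most $2^n(\Delta\epsilon)^{n/\Delta}$. The sum over $n\ge m$ is at most $2(\theta/2)^m\le\theta^m$.

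\medskip

Let $L$ be an integer exceeding the length of every edge. For $z\in\Z^d$ let $B_z=V\cap(Lz+[0,L)^d)$, and let $z(x)$ be the index of the block containing $x$. Call $(z,k)\in\Z^d\times\Z$ \emph{good} if, for all $x\in B_z$, the cells $(x,k)$ and $(x,k+1)$ are quiet and $\rho_{x,k}\le L$. Otherwise call it \emph{bad}. Put $\gamma=(8\cdot9^de^2)^{-1}$. We show that $L$ and $\epsilon_0$ can be chosen so that
\begin{equation}\label{peierls}
P(\text{all points of $A$ are bad})\le\gamma^{|A|}\qquad\text{for every finite }A\,.
\end{equation}
Let $\pi$ be the probability in (\ref{block}). The event $\{\max_{x\in B_z}\rho_{x,k}>L\}$ depends only on the cells of level $k$ in the blocks $B_{z'}$ with $|z'-z|\le1$. So these events are independent when the $z$ are congruent modulo $3$.

If all points of $A$ are bad, then either this event occurs for at least half of them, or at least half of them involve a cell that is not quiet. Each cell is involved in at most two points. So the left side of (\ref{peierls}) is at most
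$$
2^{|A|}\Big(\pi^{|A|/(2\cdot3^d)}+(2|B_0|)^{|A|}\,\theta^{|A|/4}\Big)\,.
$$
Choosing first $L$ by (\ref{block}), and then $\epsilon_0$, we get (\ref{peierls}).

\medskip

Consider the functions $F:\Z^d\to\Z$ that tend to $-\infty$ at infinity, satisfy $|F(z)-F(z')|\le1$ for $|z-z'|\le1$, and are such that all points $(z,F(z))$ are good. Our surfaces are these functions, regarded as functions on $V$ through $F(y)=F(z(y))$. Property (1) is clear.

To prove (3) we follow \cite{lip}. An \emph{admissible path} may step down from $(z,k)$ to $(z',k-1)$ if $|z'-z|\le1$. It may step up from $(z,k)$ to $(z,k+1)$ if $(z,k)$ is bad. Fix a cell $(x,k)$ and put $z_0=z(x)$. Let $F(z)$ be the supremum of the levels over $z$ that can be reached from $(z_0,k)$.

Suppose that $F(z)>k+s-|z-z_0|/2$ for some $z$. Then there is a self-avoiding admissible path with $u$ steps up and $v$ steps down, where $u>s+v/2$. For given $u$ and $v<2u$ there are at most $2^{u+v}3^{dv}\le(8\cdot9^d)^u$ candidate paths. By (\ref{peierls}), each is admissible with probability at most $\gamma^u$. So this event has probability at most $\sum_{u>s}2ue^{-2u}\le Ce^{-s}$.

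In particular $F$ is almost surely finite and tends to $-\infty$. By construction it is $1$-Lipschitz, $F(z_0)\ge k$, and the points $(z,F(z))$ are good. Since $|z(y)-z_0|\ge|y-x|/L-1$, we obtain (3) with $c_0=1/(2L)$.

\medskip

It remains to prove (2). Let $F$ be a surface. The cells $(y,F(y))$ are regular by Claim 1. For $k\in\Z$ put
$$
v_k=\max\{\bar H_{x,k}:F(x)=k\}\,,
$$
with $v_k\equiv k-1$ if the set is empty. This is a finite maximum. By Lemma \ref{least}(2), $v_k$ is balanced for the ideal stacks above $k-1$. It takes values in $[k-1,k]$ and equals $k$ on $\{F=k\}$. It equals $k-1$ on $\{F\le k-2\}$, because $\rho_{x,k}\le L$ when $F(x)=k$. Define
$$
W(y)=v_{F(y)+1}(y)\in[F(y),F(y)+1]\,.
$$

The part of $W$ in level $k$ is $u_k=(k-1)\vee(W\wedge k)$. It equals $k$ on $\{F\ge k\}$, and it equals $v_k$ on $\{F\le k\}$. We check that $u_k$ is stable for the ideal stacks above $k-1$. A vertex with $F\ge k$ carries all its instructions of level $k$, so (\ref{stable}) holds there. At a vertex with $F\le k-1$, all neighbors have $F\le k$. So $u_k=v_k$ at that vertex and at its neighbors, and (\ref{stable}) holds again. Summing over $k>f$, we see that $W\vee f$ is balanced for the ideal stacks above $f$.

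Finally, the true and the ideal counts agree at height $W(y)\vee f$. If $F(y)<f$, both equal $f$. If $F(y)\ge f$, they agree because $(y,F(y))$ is regular and $(y,F(y)+1)$ is not noisy. So $W\vee f$ is balanced for the true stacks, and we take $W_F=W$. $\square$

\section{Proof of Theorem \ref{crit}}\label{ap:crit}

We have shown that (a) implies (\ref{block}) and that (\ref{block}) implies (c). Clearly (c) implies (b). Lemma \ref{surf}, applied to $p=p^0$ with $f=0$ and $k=1$, shows that (\ref{block}) implies $P(\rho_x>L)\le Ce^{-c_0L}$, and hence (a). It remains to deduce (\ref{block}) from (b). We use a deterministic fact.

\begin{lemma}\label{det}
There is $c'>0$ with the following property. Consider stacks above $0$ in which every level lists each neighbor once. If the walk from $0$ makes $k\deg(0)$ returns without leaving $\{|y|\le L/2\}$, then $\rho_{x,j}\le L$ for all $|x|\le c'k$ and $1\le j\le k/2$.
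\end{lemma}

\noindent\textbf{Proof:} Let $H=H^0_{0,k}$, and suppose that $H(x)\ge j\ge1$. Then $H^0_{x,j}$ exists, and $H^0_{x,j}\le H\wedge j$ because constant profiles are stable. Equality in (\ref{stable}) at $x$ forces every neighbor $y$ to point $j$ times to $x$. Hence $H(y)>j-1$. Iterating, $H(x)\ge k/2$ for $|x|\le c'k$.

For such $x$ and $j\le k/2$, the profiles $H^0_{x,j}$ and $H^0_{x,j}\wedge(j-1)$ are balanced, with supports in $\{|y|\le L/2\}$. The instructions between them have level $j$ and include all those of level $j$ at $x$. Each vertex is pointed to by as many of them as it carries. Lemma \ref{least}(1) gives $\rho_{x,j}\le L$. $\square$

\medskip

Assume (b), and put $m=n^{1/(d+1)}$ and $L=\lceil2Mm\rceil$. Before its $k\deg(0)$-th return, the greedy walk leaves each vertex at most $\Delta k$ times. Take $k=\lfloor c''m\rfloor$ with $c''$ small. If the walk stays within distance $Mm$ up to time $n$, it must then have made $k\deg(0)$ returns by that time. Let
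$$
\pi_n=P\Big(\max_{|x|\le c'k}\rho_{x,1}>L\Big)\,.
$$
The levels are independent. So by (b) and Lemma \ref{det}, $(1-\pi_n)^{\lfloor k/2\rfloor}$ is bounded away from $0$ along a subsequence, and $\pi_n\to0$ along it. A bounded number of integer translates of $\{|x|\le c'k\}$ cover $[0,L)^d$, and (\ref{block}) follows. $\square$

\section{Proof of Theorem \ref{main} and further examples}\label{ap:ex}

In case (A), let $p^0$ choose uniformly among the least used edges. In case (B), assume that $b_1<\dots<b_d$, and let $p^0$ choose uniformly among those least used edges whose axis has the smallest index. The rule (\ref{def}) satisfies
$$
p\ge\frac{p^0}{1+\Delta e^{-\beta\kappa}}\,,
$$
where $\kappa=1$ in case (A), and $\kappa$ is the least of the numbers $b_{i+1}-b_i$ and $1+b_1-b_d$ in case (B). So it suffices to check condition (a) for $p^0$.

One level of the ideal stacks orders the edges at each vertex. Let $A$ be the smallest set of undirected edges which contains the edges at $x$ and is closed in the following sense: if $e\in A$ and $e'$ precedes $e$ at a common vertex, then $e'\in A$. The instructions along $A$, in both directions, satisfy the hypothesis of Lemma \ref{least}(1). So the walk that defines $\rho_x$ stays on $A$.

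Suppose that $\rho_x>L$. Take a shortest sequence of edges $a_0,\dots,a_m$ such that $x\in a_0$, the edge $a_m$ has an endpoint at distance more than $L$ from $x$, and $a_i$ precedes $a_{i-1}$ at a common vertex $x_i$ for $1\le i\le m$. By minimality the edges are distinct, $x_1\ne x$ and $x_i\ne x_{i+1}$. So they form a trail starting at $x$, with $m\ge L/C-1$.

\medskip

\emph{Case (A).} The vertices $x_1,\dots,x_m$ are distinct, since a repeated vertex would have degree at least four. The orders are independent and uniform, so a given trail meets the $m$ conditions with probability $2^{-m}$. It remains to show that the number of self-avoiding paths of length $m$ from a vertex is at most $C\lambda^m$ for some $\lambda<2$.

Choose $s$ such that $2^s$ exceeds the volume of every ball of radius $s$ in the graph distance. A directed edge has at most $4^s$ non-backtracking continuations by $2s$ steps. We claim that fewer than $4^s$ of them are self-avoiding. Otherwise there are $2^s$ continuations by $s$ steps, all self-avoiding, and two of them end at the same vertex. Follow the first until it meets the second again after they separate, and then follow the second backwards. This is a non-backtracking continuation of at most $2s$ steps which repeats a vertex, a contradiction. So we can take $\lambda=(4^s-1)^{1/(2s)}$, and $\rho_x$ has an exponential tail.

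\medskip

\emph{Case (B).} Each level lists the axes in increasing order, with the two edges of each axis in a uniform order. Along the trail the index of the axis is non-increasing, so the trail consists of straight segments along distinct axes. For integer $L$, one of these segments starts within distance $L$ of $x$ and has at least $L+1$ edges. The conditions at its interior vertices are independent, each with probability $1/2$. Hence $P(\rho_x>L)\le2d(2L+1)^d\,2^{-L}$. This completes the proof of Theorem \ref{main}. $\square$

\medskip

\emph{A rotation invariant rule on $\Z^2$.} Let $p^0$ choose uniformly if the four edges are tied. Otherwise let it choose uniformly among the least used edges that immediately follow, clockwise, an edge that is not least used. One level of its stacks has the law of one level of the stacks of the clockwise rotor walk with independent uniform initial rotors.

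By \cite[Theorem 1.1]{bp}, almost surely this rotor walk is recurrent, and its range after $4k$ returns, divided by $k$, converges in Hausdorff distance to a deterministic compact set. Apply Lemma \ref{det} to the rotor stacks, with $j=1$ and $L$ a large multiple of $k$. We get $P(\max_{|x|\le c'k}\rho_{x,1}>L)\to0$, and (\ref{block}) follows by the covering argument of Appendix \ref{ap:crit}. So (i)--(iii) hold for all small perturbations of $p^0$.

\medskip

\emph{The window in (iii).} On the hexagonal lattice, number the three edge directions and break ties in favor of the smallest number. Then $m\le2$ for the trails above, so (a) holds. The $p^0$-walk is deterministic, so $X(n+U_n)$ takes at most $w_n$ values. Hence the local limit theorem fails for it when $w_n=o(n^{2/3})$.

\end{document}
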